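\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[centering,text={15.5cm,22cm}]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\bU}{\overline{\mathcal{U}}}
\newcommand{\hU}{\widehat{\mathcal{U}}}
\newcommand{\LP}{\mathcal{LP}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\sd}{\mathbf{s}}
\newcommand{\td}{\mathbf{t}}
\newcommand{\bA}{\mathbf{A}}
\newcommand{\bT}{\mathbf{T}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\tB}{\widetilde{B}}
\newcommand{\uf}{\mathrm{uf}}
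\newcommand{\fv}{\mathrm{f}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\vol}{\mathrm{vol}}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Spec}{Spec}

\title[Rigidity of quantum cluster structures]{Rigidity of quantum cluster structures: flat quantizations of upper cluster algebras are quantum upper cluster algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Cluster structures on coordinate rings are established by a uniform geometric argument in codimension 2, whereas quantum cluster structures have required a separate noncommutative construction for each family of algebras. We prove that the classical structure forces the quantum one. For a class of seeds that contains the standard seeds of Lie theory, we classify the graded formal quantizations of a compatible Poisson bracket on the partially compactified upper cluster algebra: all of them are twists of the quantum upper cluster algebra. When the graded components are finite dimensional, the same holds for algebraic deformations over a function field, and it is enough to know that the frozen variables remain normal. No quantum seed has to be found in advance. As applications, we show that the quantized coordinate ring of a simple algebraic group is, up to twist and change of parameter, its only equivariant quantization; we obtain a quantum cluster structure on the Vinberg monoid; and we identify Kontsevich's quantization of Schubert cells.
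\end{abstract}

\maketitle

\section{Introduction}

\subsection{From classical to quantum cluster structures}
The program of Fomin and Zelevinsky \cite{FZ} begins by asking for cluster structures on the coordinate rings of Lie theoretic varieties, and for quantum cluster structures \cite{BZ} on their quantizations. The two halves of this task have been treated very differently. On the classical side there is a uniform method going back to \cite{BFZ}: one exhibits a cluster and its neighbors and checks that their charts cover the variety up to codimension 2. On the quantum side one has to find a quasi-commuting family of elements, prove the exchange relations, and establish two inclusions of noncommutative algebras. This has been done one family at a time, for quantum Schubert cells \cite{GLS,GY1}, Grassmannians \cite{GL}, double Bruhat cells \cite{GY2,QY}, simple algebraic groups \cite{QY,OQY,Dey} and, in part, configuration spaces of decorated flags \cite{IO}.

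Qin and Yakimov \cite{QY} single out the lack of a quantum counterpart of the codimension 2 method as a basic gap in the theory. Their Theorem C passes from a localization of a noncommutative algebra to the algebra itself, so it still needs a quantum cluster structure to start from. Behind their question lies the following one.
\medskip

\noindent
{\bf Problem.} {\em Suppose that a commutative algebra is known to be a partially compactified upper cluster algebra. Which of its noncommutative deformations are quantum upper cluster algebras?}
\medskip

We show that, for a broad class of seeds, the obvious necessary conditions are sufficient. Thus the classical codimension 2 argument, together with flatness, already proves the quantum theorem.

\subsection{Statements of main results}
Let $\sd$ be a quantum seed with vertex set $I=I_\uf\sqcup I_\fv$, exchange matrix $\tB$ and $\Lambda$-matrix $\Lambda$. Fix any subset $J\subset I_\fv$. We write $\bU$ for the classical upper cluster algebra over $\C$, and $\bU_q$ for the quantum one over $\Z[q^{\pm 1/2}]$, in which the frozen variables $x_j$, $j\in J$, are not inverted and the others are. Both are graded by
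\[
\Gamma:=\Z^I/\tB\,\Z^{I_\uf}.
\]
For the seeds of simple algebraic groups this is the grading by weights. If $S$ is a commutative ring, $v\in S^\times$, and $\chi:\Gamma\times\Gamma\to S^\times$ is a skew bicharacter, we denote by $\bU_{v,\chi}(S)$ the algebra obtained from $\bU_q$ by the base change $q^{1/2}\mapsto v$ followed by the cocycle twist by $\chi$.

Our results apply to \emph{admissible} seeds (Definition \ref{def:adm}). The main requirements are that $\sd$ have a green-to-red sequence, that the vertices in $J$ can be optimized, and that the quantum upper cluster algebra have a basis pointed in all seeds, such as the common triangular basis or the quantum theta basis.

Let $R$ be the local ring of a point on a smooth complex curve, $\hbar$ a uniformizer and $K$ the fraction field. A \emph{graded deformation} of $\bU$ over $R$ is a $\Gamma$-graded $R$-algebra $A$, whose components are free of finite rank, with an identification $A/\hbar A=\bU$ of graded algebras. It induces the bracket $\{a,b\}=\hbar^{-1}[a,b] \bmod \hbar$ on $\bU$.
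\medskip

\noindent
{\bf Theorem A.} {\em Let $\sd$ be an admissible seed with $\bU_0=\C$, and let $A$ be a graded deformation of $\bU$ over $R$. Assume that
\begin{enumerate}
\item $\{x_j,\bU\}\subset x_j\bU$ for all $j\in J$, which holds if the $x_j$ lift to normal elements of $A$, and
\item the bracket is not of the form $\{a,b\}=\phi(\deg a,\deg b)\,ab$ for a bilinear form $\phi$ on $\Gamma$.
\end{enumerate}
Then there are a finite extension $K'$ of $K$, a nonconstant $v\in K'$, a skew bicharacter $\chi$ and a graded isomorphism
\[
A\otimes_R K'\simeq \bU_{v,\chi}(K'),
\]
under which the quantum cluster variables are lifts of the classical ones.}
\medskip

The second hypothesis only excludes deformations that are, to first order, twists of a commutative algebra. Nothing is assumed about quasi-commuting elements, exchange relations or localizations of $A$. The bracket is not even assumed to be compatible with the cluster structure.

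Theorem A rests on a formal classification, in which the graded components may be infinite dimensional. The compatible forms are the complex skew forms $c\Lambda+\phi$ on $\Z^I$, where $\phi$ is a form on $\Gamma$. We call such a form \emph{essential} if $c\neq0$. A series $\bl=h\Lambda+\boldsymbol{\phi}$ of compatible forms, divisible by $\hbar$, defines an algebra $\hU_{\bl}$: the degreewise completion of $\bU_{v,\chi}(\C[[\hbar]])$ for $v=e^{h/2}$ and $\chi=e^{\boldsymbol{\phi}/2}$.
\medskip

\noindent
{\bf Theorem B.} {\em Let $\sd$ be an admissible seed and $\lambda$ an essential compatible form. Every graded formal quantization of $(\bU,\lambda)$ is isomorphic to $\hU_{\bl}$ for a unique series $\bl=\hbar\lambda+\hbar^2\lambda_2+\cdots$ of compatible forms.}
\medskip

When a quasi-commuting lift of one cluster is at hand, neither the field extension nor the twist is needed. This gives a quantum counterpart of the codimension 2 method.
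\medskip

\noindent
{\bf Theorem C.} {\em Let $\sd$ be an admissible seed with $\bU_0=\C$ and $\Gamma$ torsion free, and let $A$ be a graded deformation of $\bU$ over $R=\C[q^{1/2}]_{(q^{1/2}-1)}$. Suppose that the initial cluster variables have homogeneous lifts $X_i\in A$ with $X_iX_l=q^{\Lambda_{il}}X_lX_i$. Then, after rescaling the $X_i$ by units of $R$, they are the initial cluster of a quantum cluster structure
\[
A=\bU_q\otimes R .
\]}

The final section applies these results to a connected, simply connected complex simple algebraic group $G$ with weight lattice $P$.
\medskip

\noindent
{\bf Theorem D.} {\em
\begin{enumerate}
\item Every $P\times P$-graded formal quantization of the standard Poisson structure on $G$ is a twist of the quantized coordinate ring of $G$, for a suitable value $q=e^{h(\hbar)}$.
\item The quantized coordinate ring of the Vinberg monoid of $G$ over $\C(q^{1/2})$ is a quantum upper cluster algebra in which no frozen variable is inverted.
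\item If $\sd$ is admissible and $\bU$ is a polynomial ring on homogeneous generators, then Kontsevich's quantization of every essential compatible bracket on $\bU$ is one of the algebras $\hU_{\bl}$.
\end{enumerate}}

Part (2) quantizes a theorem of Song and Ye \cite{SY}, and it specializes to \cite[Theorem B]{QY} up to a rescaling of the initial variables. Part (3) covers the Schubert cells whose seeds have a connected principal part.

The proofs combine
\begin{enumerate}
\item the fact that a green-to-red sequence forces the spectrum of a finitely generated upper cluster algebra of full rank to have terminal singularities (Theorem \ref{thm:terminal}),
\item a vanishing theorem for Poisson derivations (Theorem \ref{thm:der}), which uses local cohomology along the unfrozen divisors and tropical leading terms along the frozen ones,
\item a proof that a bracket preserving the frozen divisors is automatically compatible (Proposition \ref{prop:auto}), and
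\item the uniqueness of quasi-commuting lifts of a cluster (Lemma \ref{lem:unique}), which allows us to descend from power series to algebraic functions.
\end{enumerate}

\noindent
{\bf Remark.}
\begin{enumerate}
\item The model for Theorem B is the classification of quantizations of smooth symplectic varieties and of conical symplectic singularities by $H^2$ \cite{BK,Na,Lo}. For smooth symplectic cluster varieties with inverted frozen variables it is what one expects from \cite{BK} and from the computations of cohomology in \cite{LS}. Those results do not treat degenerate brackets, frozen divisors, or the passage to $\C(q^{1/2})$. The opposite question, whether a quantum cluster algebra deforms the classical one, is studied in \cite{GLS2,DM,Q3}. Canonical singularities of locally acyclic cluster algebras were established in \cite{BMRS}.
\item Our theorems concern formal or generic $q$ and upper cluster algebras. They give no information about roots of unity or about generation by cluster variables, for which see \cite{OQY,Dey}.
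\end{enumerate}

\subsection*{Conventions}
Gradings are by $\Gamma$ unless another group is named, and a subscript $0$ denotes the component of degree zero. Completions of graded algebras are taken degree by degree. For a vector $m$ we write $[m]_+$ for its positive part.

\section{Classical and quantum cluster algebras}\label{sec:back}
This section fixes the setting. We follow the conventions of \cite[Section 2]{QY}.

\subsection{Seeds and brackets}
Let $M=\Z^I$, with standard basis $f_i$. For $k\in I_\uf$ let $p_k\in M$ be the $k$-th column of $\tB=(b_{ik})$, and put $y_k=x^{p_k}$ and $M_0=\bigoplus_k\Z p_k$. Compatibility of $\Lambda$ and $\tB$ means that
\[
\Lambda(p_k,m)=d_km_k\qquad (m\in M)
\]
for positive integers $d_k$. In particular $\tB$ has full rank. The exchange relation at $k$ reads $x_kx_k'=x^{[-p_k]_+}(1+y_k)$, and the quantum torus has the product $x^m*x^{m'}=q^{\Lambda(m,m')/2}x^{m+m'}$.

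Write $\LP=\C[x_i^{\pm1}]_{i\in I}$, and let $\U$ and $\U_q$ be the upper cluster algebras with all frozen variables inverted. By \cite[Corollary 1.9 and Lemma 4.1]{BFZ}, in every seed
\begin{equation}\label{eq:bound}
\U=\bigcap_{k\in I_\uf}B_k,\qquad B_k:=\C[x_k,\;x_k^{-1}(1+y_k)][x_i^{\pm1}]_{i\ne k}=\U[x_i^{-1}]_{i\neq k}.
\end{equation}
The algebra $B_k$ consists of the Laurent polynomials in which the coefficient of $x_k^{-s}$ is divisible by $(1+y_k)^s$ for all $s>0$. For $j\in I_\fv$, the order of vanishing $\nu_j$ along $x_j=0$ does not depend on the seed \cite[Section 2.1]{QY}. We have
\[
\bU=\bigcap_{j\in J}\U^j,\qquad \U^j:=\{a\in\U\mid\nu_j(a)\geq0\},
\]
and likewise for $\bU_q$.

A complex skew form $\beta$ on $M$ defines a biderivation of $\LP$ by $\beta(x^m,x^{m'})=\beta(m,m')x^{m+m'}$. We call $\beta$ \emph{compatible} if $\beta(p_k,f_i)=0$ whenever $i\ne k$. In that case $\beta(p_k,m)=c_km_k$ with $c_kb_{kl}=-c_lb_{lk}$. If the principal part of $\tB$ is connected, it follows that $c_k=cd_k$ for a single $c\in\C$, so $\beta=c\Lambda+\phi$ with $\phi$ a form on $\Gamma$, as in the introduction. Such a form defines a Poisson bracket which preserves $\U$, $\U^j$ and $B_k$, and which in every seed is given by a compatible form with the same $c$ \cite{GSV,BZ}.

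Let $\{\ ,\ \}$ be the bracket of an essential compatible form $\lambda=c\Lambda+\phi$. For $m=\tB n$ we have $\lambda(m,f_k)=cd_kn_k$ if $k\in I_\uf$, and $\lambda(m,f_j)=0$ if $j\in I_\fv$. Hence frozen variables Poisson commute with $\LP_0$, and
\begin{equation}\label{eq:euler}
x_l\frac{\partial g}{\partial x_l}=\sum_{k\in I_\uf}\frac{b_{lk}}{cd_k}\,x_k^{-1}\{g,x_k\}\qquad(g\in\LP_0,\ l\in I).
\end{equation}

\subsection{Admissible seeds}
An element is \emph{$m$-pointed} if it equals $x^m$ times a polynomial in the $y_k$ with constant term $1$; it then has degree $m$ in the sense of \cite{Q1}. For a seed $\td$ mutation equivalent to $\sd$, let $\phi_{\td,\sd}$ be the piecewise linear map that transforms degrees. A frozen vertex $j$ is \emph{optimized} in $\td$ if $b_{jk}(\td)\geq0$ for all $k\in I_\uf$. The seed $\sd$ is \emph{injective-reachable} if some seed contains cluster variables with degrees in $-f_k+\Z^{I_\fv}$ for all $k\in I_\uf$. This is equivalent to the existence of a green-to-red sequence, and it passes to all mutation equivalent seeds \cite[Section 2]{Q3}.

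\begin{definition}\label{def:adm}
The seed $\sd$, with its subset $J$, is \emph{admissible} if the following hold.
\begin{enumerate}
\item[(A1)] It is injective-reachable, and the principal part of $\tB$ is nonempty and connected.
\item[(A2)] The algebra $\bU$ is finitely generated, and each $j\in J$ is optimized in some seed.
\item[(A3)] The algebra $\U_q$ has a $\Z[q^{\pm1/2}]$-basis $\{L_m\}_{m\in M}$ such that $L_m$ is $\phi_{\td,\sd}(m)$-pointed in every seed $\td$, and whose specialization at $q^{1/2}=1$ is a basis of $\U$.
\end{enumerate}
\end{definition}

\begin{remark}\label{rem:adm}
The last clause of (A3) follows from the rest by \cite{Q2}. Common triangular bases \cite{Q1} satisfy (A3). By \cite{Q3} they exist for unipotent cells, double Bruhat cells, double Bott--Samelson cells and braid varieties, and their existence does not depend on the coefficients. For skew-symmetric injective-reachable seeds one may also use the quantum theta basis \cite{DM}.
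\end{remark}

Except in Section \ref{sec:sing}, where less is needed, and in Section \ref{sec:G}, where it is checked, we assume that $\sd$ is admissible. We use the notation $L_m$ for the classical basis as well.

\begin{lemma}\label{lem:basis}
For $j\in J$ put $\nu_j(m):=\nu_j(L_m)$. Then:
\begin{enumerate}
\item There is a complete rational fan on whose cones all the functions $\nu_j$ are linear, and $\nu_j(m+f_{j'})=\nu_j(m)+\delta_{jj'}$ for $j'\in I_\fv$.
\item $\nu_j(\sum_m c_mL_m)=\min\{\nu_j(m)\mid c_m\ne0\}$, both classically and in $\U_q$.
\end{enumerate}
In particular, the $L_m$ with $\nu_j(m)\geq0$ for all $j\in J$ form bases of $\bU$ and of $\bU_q$.
\end{lemma}

\begin{proof}
Work in a seed $\td$ in which $j$ is optimized. There $\nu_j(y_k)\geq0$ for all $k$, so $\nu_j(m)$ is the $j$-th coordinate of $\phi_{\td,\sd}(m)$. This gives (1). For (2), among the $m$ with $c_m\neq0$ and $\nu_j(m)$ minimal, choose one that is maximal for the dominance order of $\td$. Then $x^{\phi_{\td,\sd}(m)}$ occurs in no other term of the sum.
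\end{proof}

Choose a total order on $I_\uf$. The monomials of a homogeneous Laurent polynomial differ by factors $y^n$, and we call the one with lexicographically smallest $n$ the \emph{leading monomial}. The leading monomial of $L_m$ is $x^m$. Therefore, if a homogeneous $a\in\U$ has leading monomial $x^m$, then $L_m$ occurs in the expansion of $a$.

\begin{lemma}\label{lem:inj}
In every seed, for each $k\in I_\uf$ there is an element $\bar x_k\in\U$, which is a cluster variable times a Laurent monomial in the frozen variables, such that $x_k\bar x_k\in1+y_k\C[y]$.
\end{lemma}

\begin{proof}
By injective-reachability there is a $(-f_k)$-pointed element $\bar x_k$ of this kind. By the wall-crossing formula for cluster monomials \cite[Section 4]{GHKK}, it is the image of $x_k^{-1}$ under a finite composition of automorphisms
\[
x^p\mapsto x^p(1+y^n)^{\kappa\Lambda(\tB n,\,p)},\qquad 0\ne n\in\N^{I_\uf},\ \kappa\in\Q .
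\]
All of them preserve the ideal $y_k\C[[y]]$. Those with $n_k=0$ fix $x_k$, and the others multiply it by an element of $1+y_k\C[[y]]$. So each preserves the set $x_k^{-1}(1+y_k\C[[y]])$.
\end{proof}

\subsection{Formal quantizations}
A \emph{graded formal quantization} of $(\bU,\lambda)$ is a graded $\C[[\hbar]]$-algebra $\bA$, whose components are $\hbar$-adically complete and torsion free, with an identification $\bA/\hbar\bA=\bU$ of graded algebras under which $\hbar^{-1}[\ ,\ ]$ induces the bracket of $\lambda$. Isomorphisms are required to be graded and to be the identity modulo $\hbar$.

Put $\bT=\bigoplus_{\gamma\in\Gamma}\LP_\gamma[[\hbar]]$. Any series $\bl$ of skew forms on $M$ that is divisible by $\hbar$ defines a product $x^m*_{\bl}x^{m'}=e^{\bl(m,m')/2}x^{m+m'}$ on $\bT$. If $\bl=h\Lambda+\boldsymbol{\phi}$ is compatible, then $\hU_{\bl}$ is the closed span in $\bT$ of the basis elements of $\bU_q$, evaluated at $q^{1/2}=e^{h/2}$. It is a subalgebra for $*_{\bl}$, because the twist only rescales products of homogeneous elements. By Lemma \ref{lem:basis} it reduces to $\bU$ modulo $\hbar$ and is \emph{saturated}, that is, $\hU_{\bl}\cap\hbar\bT=\hbar\,\hU_{\bl}$.

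\section{Singularities of upper cluster algebras}\label{sec:sing}
In this section we show that $X=\Spec\U$ has no singularities in codimension 2, and we draw the consequence for Poisson ideals that will replace the use of Hartogs' theorem.

\begin{theorem}\label{thm:terminal}
Let $\sd$ be an injective-reachable quantum seed such that $\U$ is finitely generated. Then $X$ has trivial canonical class and terminal singularities. In particular, it is Cohen--Macaulay and its singular locus has codimension at least $3$.
\end{theorem}

\begin{proof}
By \eqref{eq:bound}, $X$ is normal and, for every seed $\td$, it contains the smooth open subsets $V_k(\td)=\Spec B_k(\td)$. Their union has the same regular functions as the affine variety $X$, so its complement has codimension at least $2$. Put $x_k''=x_k^{-1}(1+y_k)$. Then
\begin{equation}\label{eq:node}
d\log x_k\wedge d\log y_k=y_k^{-1}\,dx_k\wedge dx_k''.
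\end{equation}
Hence $\vol=\bigwedge_i d\log x_i$ is regular and nowhere vanishing on each $V_k$, and so on the smooth locus of $X$. Up to sign it does not depend on the seed. The discrepancy of a prime divisor $E$ over $X$ is therefore $\ord_E\vol$.

\emph{Step 1. If $\rho$ multiplicatively independent Laurent monomials of one seed restrict to nonzero constants on $E$, then $\ord_E\vol\geq\rho-1$.} Let $z$ be a local equation of $E$. Every $d\log x^m$ lies in $\Omega^1(\log E)$, and it lies in $z\,\Omega^1(\log E)$ if $x^m$ is a nonzero constant on $E$. The claim follows by completing the $\rho$ exponents to a basis of $M\otimes\Q$.

\emph{Step 2. If the center of $E$ does not meet the initial torus, then there are a seed $\td$ and $k\in I_\uf$ such that $y_k(\td)$ restricts to $-1$ on $E$.} Suppose not. Then the order along $E$ of every exchange binomial is the minimum of the orders of its two terms. Let $\nu$ be the monomial valuation on $\LP$ with $\nu(x_i)=\ord_E(x_i)$. It has the same property, since cluster variables are subtraction-free expressions in the $x_i$. By induction $\nu$ and $\ord_E$ agree on all cluster variables. Both vanish on the frozen variables, which are units. For the elements of Lemma \ref{lem:inj} we get
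\[
0\le\ord_E(\bar x_k)=\nu(\bar x_k)\le-\ord_E(x_k)\le0 .
\]
So no $x_k$ vanishes on the center of $E$, a contradiction.

Steps 1 and 2 show that all discrepancies are nonnegative. Thus $X$ has canonical singularities and is Cohen--Macaulay \cite[Theorem 5.22]{KM}. By the extension theorem \cite[Theorem 1.4]{GKKP}, a $2$-form on the smooth locus of $X$ is regular along every divisor $E$ over $X$.

\emph{Step 3. If the center of $E$ lies in the singular locus, then $\ord_E\vol\geq1$.} Work in the seed $\td$ of Step 2, so that $y_k|_E=-1$. Consider the $2$-form of Gekhtman, Shapiro and Vainshtein,
\[
\omega=\tfrac12\sum_{i,l}\epsilon_{il}\,d\log x_i\wedge d\log x_l,
\]
where $\epsilon$ is skew-symmetric, $\epsilon_{il}=b_{li}/d_i$ for $i\in I_\uf$, and $\epsilon_{il}=0$ for $i,l\in I_\fv$. For each unfrozen $i$, the part of $\omega$ involving $d\log x_i$ is $d_i^{-1}d\log x_i\wedge d\log y_i$. By \eqref{eq:node}, $\omega$ is regular on every $V_i(\td)$, hence on the smooth locus, hence along $E$. Put $n_i=N\ord_E(x_i)/d_i$ for $i\in I_\uf$, where $N>0$ clears the denominators. Since $\epsilon$ is skew-symmetric, $\ord_E(y^n)=0$, and the residue of $N\omega$ along $E$ is $\pm\, d\log(y^n|_E)$. So $y^n$ is a nonzero constant on $E$.

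The center of $E$ misses $V_k(\td)$, so $n_i\neq0$ for some $i\ne k$. As $\tB$ has full rank, $y^n$ and $y_k$ are multiplicatively independent, and Step 1 gives the claim.

Therefore $X$ is terminal, and it is smooth in codimension $2$ by \cite[Corollary 5.18]{KM}.
\end{proof}

The first half of the next proof is the argument used in \cite{MNTY} to describe the open torus orbit of symplectic leaves.

\begin{corollary}\label{cor:ideal}
Equip $\U$ with the bracket of an essential compatible form $\lambda$, and let $\fa\neq0$ be a graded Poisson ideal. Then $\fa B_k=B_k$ for all $k$, and the local cohomology $H^2_{\fa}(\U)$ vanishes.
\end{corollary}

\begin{proof}
Each linear form $\theta$ on $M$ defines a vector field by $\theta(x^m)=\theta(m)x^m$. If $\theta(M_0)=0$, it is regular on $X$ and preserves $\fa$. Let $\pi$ be the Poisson bivector and $2\rho$ the rank of $\lambda$. Since $\ker\lambda$ meets $M_0\otimes\C$ trivially, there are such fields $\theta_1,\theta_2,\dots$ for which $\pi^{\wedge\rho}\wedge\theta_1\wedge\theta_2\wedge\cdots$ is a nonzero constant multiple of $\vol^{-1}$. This polyvector has no zeros on the smooth locus. So, at every smooth point, the Hamiltonian vector fields and the $\theta_i$ span the tangent space.

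All these fields preserve $\fa$. A nonzero ideal stable under all vector fields near a smooth point is the unit ideal there. Hence the zero locus of $\fa$ lies in the singular locus. It misses $V_k$, and by Theorem \ref{thm:terminal} the ideal $\fa$ has depth at least $3$.
\end{proof}

\section{Poisson derivations}\label{sec:der}
Here we prove the vanishing theorem that drives the deformation argument. Fix an essential compatible form $\lambda$.

Let $B\subset\LP$ be a Poisson subalgebra and $\beta$ a skew form on $M$. A \emph{$\beta$-derivation} of $B$ is a derivation $\delta:B\to\LP/B$ such that
\begin{equation}\label{eq:beta}
\delta\{a,b\}=\{\delta a,b\}+\{a,\delta b\}+\beta(a,b)\quad\text{in }\LP/B .
\end{equation}
For $\beta=0$ we speak of a \emph{Poisson derivation}. Examples are $\{g,\cdot\}$ for $g\in\LP$, and the vector fields $\theta$ attached to linear forms on $M$. A $\beta$-derivation extends uniquely to any localization $B'\subset \LP$ of $B$, with values in $\LP/B'$, because the difference of the two sides of \eqref{eq:beta} is a biderivation.

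\begin{theorem}\label{thm:der}
Let $\delta$ be a $\beta$-derivation of $\bU$ of degree zero. Then $\beta$ is compatible, and $\delta=\{g,\cdot\}+\theta$ for some $g\in\LP_0$ and some linear form $\theta$ on $M$.
\end{theorem}

We begin with a homotopy formula.

\begin{lemma}\label{lem:homotopy}
Let $M_1\subset M_0$ be a subgroup, let $B\subset\LP$ be a Poisson subalgebra graded by $M/M_1$, and let $\delta$ be a Poisson derivation of $B$ of degree $m+M_1$. Suppose that $x_i$ is a unit of $B$, that $\lambda(f_i,M_1)=0$, and that $\lambda(f_i,m)\ne0$. Then $\delta=\{g,\cdot\}$ for some $g\in\LP$ of degree $m+M_1$.
\end{lemma}

\begin{proof}
The derivation
\begin{equation}\label{eq:D}
D_i:=x_i^{-1}\{x_i,\cdot\}
\end{equation}
acts in degree $p+M_1$ by the scalar $\lambda(f_i,p)$. The two Leibniz rules give $\delta D_ia-D_i\delta a=\{x_i^{-1}\delta x_i,a\}$, and the left side equals $-\lambda(f_i,m)\,\delta a$.
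\end{proof}

\subsection{The unfrozen divisors}

\begin{proposition}\label{prop:unfrozen}
Let $\delta$ be a $\beta$-derivation of $\U$ of degree zero. Then $\beta$ is compatible and $\delta=\{g,\cdot\}+\theta$ with $g\in\LP_0$.
\end{proposition}

\begin{proof}
Fix $k\in I_\uf$ and extend $\delta$ to $B_k$. This algebra is finitely generated and graded by $M/\Z p_k$, so $\delta$ is a finite sum of homogeneous components, with degrees in $M_0/\Z p_k$.

A component of nonzero degree $\tB n+\Z p_k$ is a Poisson derivation, and $n_i\neq0$ for some $i\neq k$. By Lemma \ref{lem:homotopy} it is Hamiltonian.

The component $\delta_0$ of degree zero is a $\beta$-derivation. It kills every $x_i$, because $x_i\C[y_k^{\pm1}]\subset B_k$. It sends $x_k''=x_k^{-1}(1+y_k)$ into $x_k^{-1}\C[y_k^{\pm1}]/(1+y_k)$, which is one dimensional, say to $-\kappa_kx_k^{-1}$. Thus $\delta_0$ is induced by any linear form $\theta$ with $\theta(p_k)=\kappa_k$. Since $\theta$ is a Poisson vector field, \eqref{eq:beta} shows that $\beta(B_k,B_k)\subset B_k$. For $i\neq k$ we have
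\[
\beta(x_i,x_k'')\equiv\beta(f_i,p_k)\,x_ix_k^{-1}y_k \pmod {B_k},
\]
so $\beta(f_i,p_k)=0$. Hence $\beta$ is compatible.

Choose $\theta$ with $\theta(p_k)=\kappa_k$ for all $k$ and subtract it from $\delta$. We now have elements $g_k\in\LP_0$ with
\begin{equation}\label{eq:local}
\delta a\equiv\{g_k,a\}\pmod{B_k}\qquad(a\in\U).
\end{equation}
Define the $\U$-module $Q$ by the exact sequence
\[
0\to\LP/\U\to\bigoplus_k\LP/B_k\to Q\to0,
\]
and let $\xi\in Q$ be the class of $(g_k)_k$. We must show that $\xi=0$.

For $a\in\U$ the operator $\{a,\cdot\}$ acts on $Q$, and by \eqref{eq:local} it kills $\xi$. Therefore the annihilator $\fa$ of $\xi$ is a Poisson ideal. It is graded, and it contains a power of $\prod_kx_k$, so Corollary \ref{cor:ideal} applies. Since $\fa B_k=B_k$, the $B_k$-modules $\LP$ and $\LP/B_k$ have no local cohomology with support in $\fa$. Hence
\[
\xi\in H^0_\fa(Q)\simeq H^1_\fa(\LP/\U)\simeq H^2_\fa(\U)=0 .
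\]
So there is $g\in\LP$, which we may take of degree zero, with $g\equiv g_k\pmod{B_k}$ for all $k$. By \eqref{eq:bound} and \eqref{eq:local}, $\delta=\{g,\cdot\}$.
\end{proof}

\subsection{The frozen divisors}
In the next two lemmas, $\delta$ is a Poisson derivation of $\bU$ of degree zero with values in $\U/\bU$.

\begin{lemma}\label{lem:one}
For each $j\in J$ there is $g_j\in\U_0$ such that $\delta a\equiv\{g_j,a\}\pmod{\U^j}$ for all $a\in\bU$.
\end{lemma}

\begin{proof}
Work in a seed in which $j$ is optimized. The algebra $\LP^j=\{a\in\LP\mid\nu_j(a)\ge0\}$ is an $M$-graded localization of $\bU$. Extend $\delta$ to it and decompose it into components with degrees $m\in M_0$. The component of degree $0$ vanishes, and the others are Hamiltonian by Lemma \ref{lem:homotopy}. So $\delta\equiv\{g,\cdot\}\pmod{\LP^j}$ for some $g\in\LP_0$. It remains to move $g$ into $\U$.

Suppose that $\nu_j(g)=-s<0$. Let $u_k\in\U$ be a homogeneous representative of $\delta x_k$, so that $u_k\equiv\{g,x_k\}\pmod{\LP^j}$, and put
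\[
u=-\frac1s\sum_{k\in I_\uf}\frac{b_{jk}}{cd_k}\,\bar x_ku_k\in\U_0 .
\]
All $b_{jk}$ are nonnegative. If $b_{jk}>0$, Lemma \ref{lem:inj} gives $\nu_j(\bar x_k-x_k^{-1})>0$. By \eqref{eq:euler}, modulo terms of order greater than $-s$,
\[
u\equiv-\frac1s\,x_j\frac{\partial g}{\partial x_j}\equiv g .
\]
Replace $\delta$ by $\delta-\{u,\cdot\}$ and $g$ by $g-u$, and repeat. After finitely many steps $g\in\LP^j$. Since $\U\cap\LP^j=\U^j$, the sum of the elements $u$ is the required $g_j$.
\end{proof}

\begin{lemma}\label{lem:two}
For distinct $j,j'\in J$ we have $g_j-g_{j'}\in\U^j+\U^{j'}$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem:basis}, $\U^j+\U^{j'}$ is spanned by basis elements. Let $g$ be the part of $g_j-g_{j'}$ involving the $L_m$ with $\nu_j(m)<0$ and $\nu_{j'}(m)<0$. Then
\begin{equation}\label{eq:corner}
\{g,a\}\in\U^j+\U^{j'}
\end{equation}
for all $a\in\bU$. The other frozen variables commute with $g$ and are units of $\U^j$ and $\U^{j'}$, so \eqref{eq:corner} holds for all $a\in\U^j\cap\U^{j'}$.

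Suppose that $g\ne0$, and let $x^m$ be its leading monomial. Then $0\neq m\in M_0$, so $\lambda(m,\cdot)\neq0$. Choose a maximal cone of the fan of Lemma \ref{lem:basis} containing $m$, and a lattice point $p$ in it with $\lambda(m,p)\ne0$. Subtract $\nu_j(p)f_j+\nu_{j'}(p)f_{j'}$ from $p$. This does not change $\lambda(m,p)$, and we obtain
\[
\nu_j(p)=\nu_{j'}(p)=0,\qquad \nu_j(m+p)=\nu_j(m)<0,\qquad\nu_{j'}(m+p)=\nu_{j'}(m)<0 .
\]
The leading monomial of $\{g,L_p\}$ is $x^{m+p}$, so $L_{m+p}$ occurs in it. This contradicts \eqref{eq:corner}.
\end{proof}

\noindent
\emph{Proof of Theorem \ref{thm:der}.}
Apply Proposition \ref{prop:unfrozen} to the extension of $\delta$ to $\U$. We find that $\beta$ is compatible, so $\beta(\bU,\bU)\subset\bU$ and $\delta$ is a Poisson derivation. After subtracting $\{g,\cdot\}+\theta$, we may also assume that $\delta$ takes values in $\U/\bU$. By Lemma \ref{lem:two}, for each $m$ the coefficient $c_m$ of $L_m$ in $g_j$ is the same for all $j$ with $\nu_j(m)<0$. Put $c_m=0$ if there is no such $j$. Then $g'=\sum c_mL_m$ satisfies $g'\equiv g_j\pmod{\U^j}$ for all $j\in J$. By Lemma \ref{lem:one}, $\delta=\{g',\cdot\}$.
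\qed

\section{Formal quantizations}\label{sec:formal}
This section contains the proof of Theorem B. Let $\bA$ be a graded formal quantization of $(\bU,\lambda)$.

\subsection{Quantization of the torus}
Choose homogeneous lifts $X_i\in\bA$ of the $x_i$. In $\bA/\hbar^n$ all inner derivations are nilpotent, so the $X_i$ generate an Ore set. Localizing and passing to the limit over $n$, we obtain a graded formal quantization $\bA'$ of $(\LP,\lambda)$, which contains $\bA$ as a saturated subalgebra.

Write $(X,Y)=XYX^{-1}Y^{-1}$. Conjugation by $X_i$ is an automorphism $\sigma_i\equiv1+\hbar D_i\pmod{\hbar^2}$, with $D_i$ as in \eqref{eq:D}. For elements $u_i\equiv1+\hbar^ng_i\pmod{\hbar^{n+1}}$ of degree zero, $n\geq1$, we have $(u_iX_i,u_lX_l)=u_i\,\sigma_i(u_l)\,(X_i,X_l)\,\sigma_l(u_i)^{-1}u_l^{-1}$. Hence
\begin{equation}\label{eq:comm}
(u_iX_i,u_lX_l)\equiv(X_i,X_l)\big(1+\hbar^{n+1}(D_ig_l-D_lg_i)\big)\pmod{\hbar^{n+2}} .
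\end{equation}
On a monomial $x^m$ with $0\ne m\in M_0$, the commuting operators $D_i$ act by scalars that are not all zero. Consequently,
\begin{equation}\label{eq:koszul}
\text{the Koszul complex of the $D_i$ on $\LP_0/\C$ is exact.}
\end{equation}

\begin{lemma}\label{lem:torus}
There is a series $\bl\equiv\hbar\lambda\pmod{\hbar^2}$ of skew forms on $M$ such that $\bA'\simeq(\bT,*_{\bl})$.
\end{lemma}

\begin{proof}
Suppose that we have lifts $X_i\in\bA'$ and a series $\bl$ such that
\[
c_{il}:=e^{-\bl_{il}}(X_i,X_l)\equiv1+\hbar^n\beta_{il}\pmod{\hbar^{n+1}},\qquad\beta_{il}=-\beta_{li}\in\LP_0 .
\]
For $n=2$ this holds with $\bl=\hbar\lambda$. Reversing the product $X_iX_lX_r$ in the two possible ways gives $c_{il}\,\sigma_l(c_{ir})\,c_{lr}=\sigma_i(c_{lr})\,c_{ir}\,\sigma_r(c_{il})$. Modulo $\hbar^{n+2}$ this says that
\[
D_i\beta_{lr}-D_l\beta_{ir}+D_r\beta_{il}=0 .
\]
By \eqref{eq:koszul}, $\beta_{il}=\kappa_{il}-(D_ig_l-D_lg_i)$ with $\kappa_{il}\in\C$ and $g_i\in\LP_0$. Replace $X_i$ by $(1+\hbar^{n-1}g_i)X_i$, using any lifts of the $g_i$, and $\bl$ by $\bl+\hbar^n\kappa$. By \eqref{eq:comm} the congruence now holds for $n+1$. In the limit we get $X_iX_l=e^{\bl_{il}}X_lX_i$, and the normalized monomials in the $X_i$ form a topological basis of $\bA'$.
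\end{proof}

\subsection{Existence of the isomorphism}
We now regard $\bA$ as a closed, saturated, graded subalgebra of $(\bT,*_{\bl})$. Write $\bl=\sum_{s\geq1}\hbar^s\lambda_s$ and $\bl_n=\sum_{s\le n}\hbar^s\lambda_s$. We prove the following by induction on $n$.
\begin{quote}
The forms $\lambda_1,\dots,\lambda_n$ are compatible and, after applying a graded automorphism of $(\bT,*_{\bl})$, the subspaces $\bA$ and $\hU_{\bl_n}$ have the same image in $\bT/\hbar^n\bT$.
\end{quote}
For $n=1$ this is the hypothesis. Assume it for $n$. Given $a\in\bU$, choose lifts $a'\in\bA$ and $a''\in\hU_{\bl_n}$ that are congruent modulo $\hbar^n$, and let $\delta a\in\LP/\bU$ be the class of $\hbar^{-n}(a'-a'')$ modulo $\hbar$.

This class does not depend on the choices. Indeed, two choices differ by $(\hbar b',\hbar b'')$ with $b'\in\bA$, $b''\in\hU_{\bl_n}$ and $b'\equiv b''\pmod{\hbar^{n-1}}$. Modulo $\hbar^n$ the element $b'$ lies in $\hU_{\bl_n}$, so saturation shows that $\hbar^{1-n}(b'-b'')$ reduces to an element of $\bU$.

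The products $*_{\bl}$ and $*_{\bl_n}$ agree modulo $\hbar^{n+1}$, so $\delta$ is a derivation. Their commutators, divided by $\hbar$, differ by $\hbar^n\lambda_{n+1}$ modulo $\hbar^{n+1}$, so $\delta$ is a $\lambda_{n+1}$-derivation. It has degree zero. By Theorem \ref{thm:der}, $\lambda_{n+1}$ is compatible and $\delta=\{g,\cdot\}+\theta$. The graded automorphism
\[
\exp(-\hbar^{n-1}\ad g)\,\exp(-\hbar^n\theta)
\]
of $(\bT,*_{\bl})$ is congruent to $1-\hbar^n(\{g,\cdot\}+\theta)$ modulo $\hbar^{n+1}$. After applying it to $\bA$ we have $\delta=0$, which means that $\bA$ and $\hU_{\bl_n}$ agree modulo $\hbar^{n+1}$. The same is true of $\hU_{\bl_n}$ and $\hU_{\bl_{n+1}}$. This completes the induction.

The automorphism used at step $n$ is the identity modulo $\hbar^n$. So the infinite composition converges, and it carries $\bA$ onto $\hU_{\bl}$.

\subsection{Uniqueness}
The uniqueness of $\bl$ in Theorem B is contained in the next lemma, which thus finishes the proof of that theorem.

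\begin{lemma}\label{lem:unique}
Let $X_i\in\hU_{\bl}$ be homogeneous lifts of the classical $x_i$ that commute with each other up to scalars. Then there are an automorphism $\Phi$ of the quantization $\hU_{\bl}$ and scalars $c_i\in1+\hbar\,\C[[\hbar]]$ such that $\Phi(X_i)=c_ix_i$. In particular $X_iX_l=e^{\bl_{il}}X_lX_i$. If $\bU_0=\C$, one can take $\Phi=1$.
\end{lemma}

\begin{proof}
Write $X_i=u_i*x_i$ in $\bT$. Suppose that, after rescaling the $X_i$, we have $u_i\equiv1+\hbar^ng_i\pmod{\hbar^{n+1}}$, where $n\geq1$ and the $g_i\in\LP_0$ have no constant terms. By \eqref{eq:comm}, $D_ig_l-D_lg_i$ is a constant, hence zero. By \eqref{eq:koszul}, $g_i=D_ig$ for some $g\in\LP_0$. Saturation gives $\{x_i,g\}=x_ig_i\in\bU$ for all $i$.

Now use \eqref{eq:euler}. For $l\in I_\uf$ its right side lies in $B_l$, because $b_{ll}=0$. The description of $B_l$ by the coefficients of the negative powers of $x_l$ then shows that $g\in B_l$. For $l\in J$ its right side has $\nu_l\geq0$, so $\nu_l(g)\geq0$. Thus $g\in\bU_0$.

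Lift $g$ to an element of degree zero in $\hU_{\bl}$. Applying $\exp(\hbar^{n-1}\ad g)$ removes the $g_i$, and we continue with $n+1$. If $\bU_0=\C$, then $g$ is a constant and the $g_i$ were already zero.
\end{proof}

\section{Algebraic deformations}\label{sec:alg}
In this section we prove Theorems A and C. We assume throughout that $\bU_0=\C$.

\subsection{Compatibility is automatic}

\begin{proposition}\label{prop:auto}
Let $\beta$ be a skew biderivation of $\bU$ of degree zero such that $\beta(x_j,\bU)\subset x_j\bU$ for all $j\in J$. Then $\beta$ is given by a compatible form.
\end{proposition}

\begin{proof}
The extension of $\beta$ to $\U$ satisfies $\nu_j(\beta(a,b))\geq\nu_j(a)+\nu_j(b)$ for $j\in J$. In any seed we can write $\beta=\sum_{m\in M_0}x^m\beta_m$, a finite sum in which the $\beta_m$ are skew forms. Assume that $\beta\ne0$.

\emph{Step 1. In every seed, and for every order on $I_\uf$, the leading monomial of $\beta$ is $1$.} Let it be $x^m$. Choose a full dimensional cone containing $m$ on which all $\nu_j$ are linear, and lattice points $p,p'$ in it with $\beta_m(p,p')\neq0$. Here the basis is indexed by degrees in the chosen seed. The leading monomial of $\beta(L_p,L_{p'})$ is $x^{m+p+p'}$. By Lemma \ref{lem:basis},
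\[
\nu_j(m)+\nu_j(p)+\nu_j(p')=\nu_j(m+p+p')\geq\nu_j(p)+\nu_j(p') .
\]
So $\nu_j(m)\geq0$ for all $j\in J$. Thus $L_m\in\bU_0=\C$, and $m=0$.

Putting each vertex first in turn, we conclude that in every seed the coefficients of $\beta$ are polynomials in the $y_k$, and that $\beta_0\neq0$.

\emph{Step 2. The form $\beta_0$ is compatible.} Write $\langle a,b\rangle=\beta(a,b)/ab$. Fix $k\in I_\uf$, and let $y_l'$ be the $y$-variables of the seed obtained by mutation at $k$. Then $y_k'=y_k^{-1}$ and $y_l'\in y_l\,\C(y_k)^\times$ for $l\neq k$. Let $\varepsilon$ denote the specialization $y_l\mapsto0$ for all $l\ne k$.

For $i,l\neq k$, Step 1 in the two seeds shows that $\varepsilon\langle x_i,x_l\rangle$ lies in $\C[y_k]\cap\C[y_k^{-1}]=\C$. Hence $\varepsilon\langle x_i,y_k\rangle=\beta_0(f_i,p_k)$. The exchange relation gives
\[
\langle x_i,x_k\rangle+\langle x_i,x_k'\rangle-\langle x_i,x^{[-p_k]_+}\rangle=\frac{y_k}{1+y_k}\,\langle x_i,y_k\rangle .
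\]
Under $\varepsilon$ the left side becomes a Laurent polynomial in $y_k$. Therefore $\beta_0(f_i,p_k)=0$.

It follows that $\beta-\beta_0$ also satisfies the hypotheses of the proposition. It has no constant term, so it vanishes by Step 1.
\end{proof}

\subsection{Descent}
Let $A$ be a graded deformation of $\bU$ over $R$ whose bracket is given by an essential compatible form, and identify the completion of $R$ with $\C[[\hbar]]$. By Theorem B we may identify $A\otimes\C[[\hbar]]$ with some $\hU_{\bl}$. Let $v$ and $\chi$ be the corresponding parameters. From now on $x_i$ and $x^m$ denote the quantum cluster variables and normalized monomials in $\hU_{\bl}$.

\begin{lemma}\label{lem:descent}
Let $R\subset S\subset\C[[\hbar]]$ be a discrete valuation ring with completion $\C[[\hbar]]$ which contains $v$ and the values of $\chi$. Put $A_S=A\otimes S$. Suppose that $X_i=c_ix_i\in A_S$ for some $c_i\in1+\hbar\,\C[[\hbar]]$, and write $c^m=\prod_i c_i^{m_i}$.
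\begin{enumerate}
\item We have $c^m\in 1+\hbar S$ for all $m\in M_0$.
\item If all $c_i=1$, then $A_S=\bU_{v,\chi}(S)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $m\in\N^I$ the element $X^m:=c^mx^m$ lies in $A_S$. Left multiplication by it is injective modulo $\hbar$, so in each degree its cokernel is a free $S$-module of finite rank.

(1) The quantum exchange relation at $k$ shows that $X^{[-p_k]_+}+\epsilon\,c^{-p_k}X^{[p_k]_+}$ lies in $X_k\,\hU_{\bl}$, for some $\epsilon\in S^\times$. The image of $X^{[p_k]_+}$ in $A_S/X_kA_S$ is nonzero modulo $\hbar$, since the classical monomial with exponent $[p_k]_+-f_k$ is not in $\U$. So it is part of a basis, and comparing coordinates gives $c^{-p_k}\in S$.

(2) Let $L_m$ be a basis element of $\bU_q$. For a suitable $p\in\N^I$, the product $x^p*L_m$ is an $S$-linear combination of monomials with nonnegative exponents, so it lies in $A_S$. Its image in $A_S/x^pA_S$ vanishes after completion, hence vanishes. Therefore $L_m\in A_S$. These elements form a basis modulo $\hbar$, so they form a basis of $A_S$ by Nakayama's lemma.
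\end{proof}

Suppose that the character $m\mapsto c^m$ of $M_0$ extends to a character $c'$ of $M$ with values in $1+\hbar S$. Then $c/c'$ is a character of $\Gamma$, and so it defines an automorphism of $\hU_{\bl}$. Changing the identification by this automorphism, we arrange that
\begin{equation}\label{eq:rescale}
x_i=c'(f_i)^{-1}X_i\in A_S .
\end{equation}

\noindent
\emph{Proof of Theorem A.}
By Proposition \ref{prop:auto} and hypothesis (1), the bracket of $A$ is compatible. By hypothesis (2) it is essential. So we are in the setting above, and $v$ is not constant.

The relations $X_iX_l=q_{il}X_lX_i$ are polynomial equations over $R$ in the scalars $q_{il}$ and the finitely many coordinates of elements $X_i\in A_{\deg x_i}$. They have the solution $X_i=x_i$ over $\C[[\hbar]]$. By Greenberg's approximation theorem \cite{Gr}, they have a solution over the henselization $R^h$ which agrees with this one modulo $\hbar$. By Lemma \ref{lem:unique}, it satisfies $X_i=c_ix_i$ and $q_{il}=e^{\bl_{il}}$.

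The group $1+\hbar R^h$ is divisible, and $1+\hbar\,\C[[\hbar]]$ is torsion free. Hence $v$ and the values of $\chi$ lie in $R^h$, and the character in Lemma \ref{lem:descent}(1) extends to $M$. By \eqref{eq:rescale} we may assume that $x_i\in A\otimes R^h$.

Let $K'$ be the field generated over $K$ by $v$, the values of $\chi$ and the coordinates of the $x_i$. It is a finite extension. Lemma \ref{lem:descent}(2) for $S=K'\cap\C[[\hbar]]$ gives $A_S=\bU_{v,\chi}(S)$, and the theorem follows.
\qed
\medskip

\noindent
\emph{Proof of Theorem C.}
Use the parameter $\hbar=\log q$ in the completion. The bracket of $A$ agrees with that of $\Lambda$ on a transcendence basis, hence everywhere. By Theorem B and Lemma \ref{lem:unique}, we have $\bl=\hbar\Lambda$ and $X_i=c_ix_i$. Thus $v=q^{1/2}$ and $\chi=1$. Since $\Gamma$ is torsion free, $M_0$ is a direct summand of $M$, so \eqref{eq:rescale} is available for $S=R$. Now apply Lemma \ref{lem:descent}(2).
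\qed

\section{Simple algebraic groups and Vinberg monoids}\label{sec:G}
We end with the proof of Theorem D. Let $G$ have rank $r$, fundamental weights $\varpi_i$, simple roots $\alpha_i$, Cartan matrix $(c_{ij})$ and root lattice $Q$.

\subsection{The Berenstein--Zelevinsky seed}
Let $\sd$ be the seed attached to the signed word $(\underline\zeta,-\underline\eta)$, where $\underline\zeta$ and $\underline\eta$ are reduced words for the longest element $w_0$; see \cite[Sections 2.2, 4.2 and 6]{QY}. Take $J=I_\fv$. Each vertex $k$ has a level $i_k\in\{1,\dots,r\}$, and $x_k$ is a generalized minor $\Delta_{\gamma_k,\delta_k}$ of the representation with highest weight $\varpi_{i_k}$. One of $\gamma_k,\delta_k$ equals $\varpi_{i_k}$. There are $2r$ frozen vertices. We use the following facts.
\begin{itemize}
\item $\bU=\C[G]$ \cite[Appendix B]{QY}.
\item The corresponding quantum minors quasi-commute, with exponents given by the compatible matrix $\Lambda$ \cite[Section 10]{BZ}.
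\item The seed and its opposite are injective-reachable and have common triangular bases \cite{Q3}.
\item Each frozen vertex is joined to a single unfrozen vertex in a suitable seed \cite[Section 6]{QY}.
\end{itemize}
A frozen vertex with a single neighbor can be optimized. Indeed, if its entry is negative, a green-to-red sequence of the opposite seed makes its row nonnegative.

Let $k(i)$ be the position of the last letter $i$ in $\underline\zeta$, and for an unfrozen $k$ let $k^-$ be the preceding vertex of the same level. The explicit exchange matrix in \cite[Section 2.2]{QY} has the following properties.
\begin{enumerate}
\item[(a)] Its square submatrix with columns $k$ and rows $k^-$, for $k\in I_\uf$, is triangular with diagonal entries $\pm1$.
\item[(b)] Up to a common sign, the entries of column $k(i)$ on level $j$ add up to $c_{ji}$. So $\sum_lb_{l,k(i)}\varpi_{i_l}=\pm\alpha_i$.
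\item[(c)] For every other unfrozen $k$ we have $\sum_lb_{lk}\varpi_{i_l}=0$. This follows from the homogeneity of $y_k$, because the neighbors $l$ of $k$ either all have $\gamma_l=\varpi_{i_l}$ or all have $\delta_l=\varpi_{i_l}$.
\item[(d)] Consecutive unfrozen vertices of one level are joined, and $k(i)$ has an unfrozen neighbor on each level $j$ adjacent to $i$. Here one uses that $ij$ and $ji$ are subwords of every reduced word for $w_0$.
\end{enumerate}
By (d) the principal part is connected, so $\sd$ is admissible. By (a) the group $\Gamma$ is free of rank $2r$. The weights $(\gamma_k,\delta_k)$ span a lattice of rank $2r$, so $\Gamma$ embeds in $P\times P$.
\medskip

\noindent
\emph{Proof of Theorem D(1).}
The standard Poisson structure is the semiclassical limit of the quantized coordinate ring $R_q[G]$, so it is the bracket of $\Lambda$. A $P\times P$-grading on a quantization is a $\Gamma$-grading. By Theorem B the quantization is some $\hU_{\bl}$. This is a twist of the completion of $\bU_q$ at $q=e^h$, and $\bU_q$ is a form of $R_q[G]$ by \cite[Theorem B]{QY}.
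\qed

\subsection{The Vinberg monoid}
For a dominant weight $\eta$, let $C(\eta)\subset\C[G]$ be the span of the matrix coefficients of the irreducible module $V(\eta)$. The coordinate ring of the Vinberg monoid \cite{V} is
\[
\V=\bigoplus_{\eta\in P^+,\ \alpha\in Q^+}C(\eta)\,e^{\eta+\alpha}\subset\C[G]\otimes\C[P] .
\]
The same formula in $R_q[G]\otimes\C[P]$, with the $e^\eta$ central, defines its quantized coordinate ring $\V_q$. Both are graded by $P^3$, with finite dimensional components, and the component of degree zero consists of the scalars.

Put $\hat x_k=x_ke^{\varpi_{i_k}}$ and $z_i=e^{\alpha_i}$. Extend $\sd$ to a seed $\hat\sd$ with cluster $(\hat x_k,z_i)$, in which the $z_i$ are frozen and central, by requiring that the $y$-variables do not change. By (b) and (c) this is possible, and $z_i$ is joined only to $k(i)$. The next lemma is a form of the theorem of Song and Ye \cite{SY}, in the spirit of the liftings of \cite{Fr}. We include a proof in order to fix the seed.

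\begin{lemma}\label{lem:vinberg}
We have $\V=\bU(\hat\sd)$, with no frozen variable inverted.
\end{lemma}

\begin{proof}
Invert the $z_i$. Both algebras then become the span of the elements $ae^\eta$, where $a\in\C[G]$ has central character $\eta+Q$. For $\bU(\hat\sd)$ this follows from \eqref{eq:bound} and from $\bU(\sd)=\C[G]$. It remains to show that such an element lies in $\V$ if and only if its Laurent expansion has no negative powers of the $z_i$.

The algebra $\V$ is free over $\C[z_1,\dots,z_r]$. Its quotient by the $z_i$ is the domain $\bigoplus_\eta V(\eta)^*\otimes V(\eta)$ with the Cartan product, in which $\hat x_k$ becomes a product $\xi_{\gamma_k}\otimes v_{\delta_k}$ of extremal vectors. The distinct $\xi_{\gamma_k}$ are algebraically independent, since they correspond to the cluster variables $\Delta_{\gamma_k,\varpi_{i_k}}$. The same holds for the distinct $v_{\delta_k}$. As one of $\gamma_k,\delta_k$ is $\varpi_{i_k}$, the $\hat x_k$ are algebraically independent in the quotient.

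By the graded Nakayama lemma, the monomials in the $\hat x_k$ form part of a $\C[z]$-basis of $\V$, and multiplication by such a monomial is split injective over $\C[z]$. Clearing denominators now gives the claim.
\end{proof}

\noindent
\emph{Proof of Theorem D(2).}
The seed $\hat\sd$ has the same principal part as $\sd$, and the new frozen vertices have a single neighbor each. By Remark \ref{rem:adm} and Lemma \ref{lem:vinberg} it is admissible. By (a) its grading group is free of rank $3r$, and as before it embeds in $P^3$.

Let $R=\C[q^{1/2}]_{(q^{1/2}-1)}$. The irreducible modules of the quantum group have $R$-forms specializing to the $V(\eta)$, and their tensor products decompose over $R$ as they do at $q=1$. So their matrix coefficients span an $R$-form of $\V_q$ that is a graded deformation of $\V$. The quantum minors multiplied by $e^{\varpi_{i_k}}$, together with the $z_i$, are quasi-commuting lifts of the cluster of $\hat\sd$. Theorem C gives
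\[
\V_q\simeq\bU_q(\hat\sd)\otimes\C(q^{1/2}).\qquad\qed
\]

\begin{remark}
By (a), the character $c'$ in \eqref{eq:rescale} can be chosen so that the $z_i$ are not rescaled. Setting $z_i=1$ then gives $R_q[G]\simeq\bU_q(\sd)\otimes\C(q^{1/2})$. Thus \cite[Theorem B]{QY}, up to a rescaling of the quantum minors, is obtained from its classical version without using the quantum cluster structure on the open double Bruhat cell.
\end{remark}

\subsection{Kontsevich's quantization}
\noindent
\emph{Proof of Theorem D(3).}
Kontsevich's star product \cite{Ko} on a polynomial ring is given by bidifferential operators that are built from the Poisson bivector in a way that commutes with linear changes of coordinates. If the generators are homogeneous and the bracket has degree zero, the product preserves the grading. So it defines a graded formal quantization, and Theorem B applies.
\qed
\medskip

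For example, the seeds $\dot\sd$ attached to signed words in \cite[Section 2.2]{QY} are admissible whenever their principal part is nonempty and connected, and for them $\bU$ is the polynomial ring on the fundamental variables. For a reduced word, $\bU_q$ is a form of the quantum Schubert cell algebra \cite{GLS,GY1}. Kontsevich's formula, whose coefficients are integrals over configuration spaces, therefore produces a twist of that algebra.

\end{document}
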